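\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cG{\mathcal{G}}
\def\cJ{\mathcal{J}}
\def\cO{\mathcal{O}}
\def\ad{\mathop{\rm ad}\nolimits}
\def\gr{\mathop{\rm gr}\nolimits}
\def\ord{\mathop{\rm ord}\nolimits}
\def\Alg{\mathrm{Alg}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\baselineskip=15pt
\noindent {\LARGE \textbf{Compatible brackets and group algebras without rigid deformations}}
\vskip1cm
\hfill
\begin{minipage}{13cm}
{\bf Abstract}

We investigate deformations of modular group algebras by reducing them to linear families of compatible Poisson brackets. For each prime $p$ we find $p$-groups $P$ whose group algebra in characteristic $p$ stays local under every deformation and is not a degeneration of any other algebra. It follows that this algebra cannot be deformed to a geometrically rigid one, which disproves a conjecture of Gerstenhaber, Giaquinto and Schaps. The examples include a Heisenberg group of order $p^{21}$, and there are at least $p^{2N^3/27-O(N^2)}$ of them among the groups of order $p^N$.
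\end{minipage}

\vskip1cm
\centerline{\Large\bf Introduction}
\medskip

Let $k$ be an algebraically closed field. The associative multiplications on $k^D$ form an affine variety $\Alg_D$, and the orbits of $GL_D$ on it are the isomorphism classes. An algebra is called {\it geometrically rigid} if its orbit is open. An algebra $A$ is a {\it degeneration} of $B$ if it lies in the closure of the orbit of $B$. A {\it deformation} of $A$ is an algebra $\cA$ over $\cO=k[[t]]$, free as a module, with $\cA/t\cA=A$. We say that $\cA$ is separable, rigid or local if it becomes so over an algebraic closure $\bar K$ of $K=k((t))$.

Donald and Flanigan \cite{DF} conjectured that the group algebra $kG$ of a finite group always has a separable deformation. Such deformations are known for groups with a cyclic or a normal abelian Sylow subgroup \cite{Sc,GS}, for all but six reflection groups \cite{GGS}, for the generalized quaternion groups \cite{BG,Gi} and for a family of metacyclic groups \cite{GA}. Gerstenhaber and Green \cite{GGr} showed that a separable deformation forces $HH^1(kG)\ne0$ in the modular case. This consequence was proved in \cite{FJL} from the classification of finite simple groups; see \cite{ABR} for its present state for blocks.

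Gerstenhaber, Giaquinto and Schaps \cite{GGS} proposed a weaker conjecture, meant to remain true even if separable deformations fail to exist and still to explain the non-vanishing of $HH^1$. (At that time the quaternion group was believed to have no separable deformation; this was corrected in \cite{BG}.) Their conjecture concerns reductions modulo $p$ of a class of algebras that contains $\Z G$. For groups it reads as follows.

{\bf Conjecture} \cite{GGS}. For every finite group $G$, the algebra $kG$ can be deformed to a geometrically rigid algebra.

The results listed above confirm it for the corresponding groups, and we know of no published negative result. Excluding separable deformations would not decide it, since many rigid algebras, for instance the algebras of triangular matrices, are not semi-simple.

We show that the conjecture is false in every positive characteristic. In Section {\bf 1} we define {\it admissible} $p$-groups by two linear conditions on the commutator map. The Heisenberg groups of order $q^7$ over $\F_q$, where $q=p^m$ and $m\ge3$, are admissible.

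{\bf Main Theorem.} Let $P$ be an admissible $p$-group and let $k$ have characteristic $p$. Then:

{\bf 1.} Every deformation of $kP$ is local.

{\bf 2.} If $kP$ is a degeneration of an algebra $B$, then $B\cong kP$.

{\bf 3.} No irreducible component of $\Alg_{|P|}$ passing through $kP$ contains a dense orbit. In particular, no deformation of $kP$ is geometrically rigid.

Our approach has some resemblance to the work of Odesskii and Sokolov \cite{OS} on {\it compatible} multiplications, that is, on deformations linear in the parameter. They bring the second multiplication to a minimal form and then split the associativity identity by linear independence. They also show (\cite{OS}, Theorem 1.1 and the second remark after it) that a linear family of multiplications and a polynomial define an algebra which is the sum of the members of the family at the roots of the polynomial, provided the roots are distinct. The group algebra of a $p$-group of class two resembles the opposite extreme, with the polynomials $Z_a^p$. We show that the leading part of an arbitrary deformation is again a linear family, now of Poisson brackets. We determine this family from a minimal form and the associativity identity, and prove that the roots cannot be moved apart. A compatible multiplication then shows that $kP$ itself is not rigid.

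Two other ideas have been used before. The $p$-th powers of Hamiltonian derivations play a central role in quantization in characteristic $p$ \cite{BK}. Proving that all deformations of an algebra are local by examining those of negative degree is familiar from Hilbert schemes of points \cite{Je}.

Section {\bf 1} contains the definitions, the examples and a lemma on compatible brackets. In Section {\bf 2} we prove that the filtration by powers of the commutator ideal survives in any deformation, and deduce statement {\bf 1}. Statements {\bf 2} and {\bf 3} are proved in Section {\bf 3}. In Section {\bf 4} we show that a random commutator map is admissible. Some questions left open are listed in the Conclusion.

\section{Admissible groups and compatible brackets}

From now on $k$ has characteristic $p$. Let $P$ be a non-abelian $p$-group such that $W=[P,P]$ is central and both $W$ and $V=P/W$ are elementary abelian, of ranks $m$ and $n$. We regard $V$ and $W$ as vector spaces over $\F_p$. The commutator $(g,g')=gg'g^{-1}g'^{-1}$ induces an alternating map $\omega:V\times V\to W$.

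Fix a basis $e_1,\dots,e_n$ of $V$ and preimages $g_1,\dots,g_n\in P$. Choose pairs $i_a<j_a$, $a=1,\dots,m$, such that the commutators $(g_{i_a},g_{j_a})$ form a basis of $W$. Let $\omega^1,\dots,\omega^m$ be the components of $\omega$ in this basis, and put $\omega^a_{ij}=\omega^a(e_i,e_j)$. Thus $\omega^b_{i_aj_a}=\delta^b_a$. For $v\in V$ let
$$V_v=\{u\in V:\ \omega(u,v)=0\}.$$

{\bf Definition.} The group $P$, or the map $\omega$, is called admissible if the following holds for every non-zero $v\in V$:

{\bf 1.} The codimension of $V_v$ in $V$ is at least $3$.

{\bf 2.} If $\eta_1,\dots,\eta_m$ are linear forms on $V_v$ and $\sum_a\omega^a\wedge\eta_a=0$ on $V_v$, then all $\eta_a$ are zero.

These are conditions on ranks of linear maps, so they can be checked over $\F_p$ or over $k$. Since $V_v\ne0$, the second one implies that $\omega^1,\dots,\omega^m$ are linearly independent on $V_v$, and that $\dim V_v\ge3$.

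{\bf Example 1.1.} Let $q=p^m$ with $m\ge3$, and let $P=\F_q^3\times\F_q^3\times\F_q$ with the product
$$(a,b,c)(a',b',c')=(a+a',\,b+b',\,c+c'+a\cdot b').$$
Here $\omega$ is a symplectic form on $V=\F_q^6$. The subspace $V_v$ is a hyperplane over $\F_q$, so its codimension over $\F_p$ is $m$. We have $V_v\otimes_{\F_p}k=\oplus_\iota T_\iota$, where $\iota$ runs over the embeddings $\F_q\to k$. The span of the $\omega^a$ has a basis $\omega^\iota$, where $\omega^\iota$ is a form of rank $4$ on $T_\iota$, extended by zero. Suppose that $\sum\omega^\iota\wedge\eta_\iota=0$. The components in $\Lambda^2T_\iota^*\otimes T_{\iota'}^*$ with $\iota'\ne\iota$ show that $\eta_\iota\in T_\iota^*$. Then $\omega^\iota\wedge\eta_\iota=0$, and $\eta_\iota=0$ because the rank of $\omega^\iota$ exceeds $2$. Hence $P$ is admissible.

In the rest of Sections 1--3 the group $P$ is admissible, $A=kP$, and $V^*={\rm Hom}(V,k)$.

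Let $J$ be the ideal of $A$ generated by all $[a,b]=ab-ba$. It is generated by the central elements $(g_{i_a},g_{j_a})-1$, and $[J^d,J^{d'}]\subset J^{d+d'+1}$. Therefore $\cG=\oplus_d J^d/J^{d+1}$ is a graded commutative algebra with a Poisson bracket of degree $1$. Put $S=k[Z_1,\dots,Z_m]$ and $Q=\sum_aZ_a\omega^a$. Then
\begin{equation}\label{G}
\cG=k[V]\otimes S/(Z_1^p,\dots,Z_m^p),\qquad \{X^u,X^v\}=Q(u,v)X^{u+v},\qquad \{Z_a,\cdot\}=0.
\end{equation}
Here $X^v$, $v\in V$, is the group basis of $k[V]$, and $Z_a$ is the class of $(g_{i_a},g_{j_a})-1$. We write $X_i=X^{e_i}$. In degrees less than $p$ the second factor in (\ref{G}) coincides with $S$.

Formula (\ref{G}) describes a linear family of $m$ pairwise compatible brackets on $k[V]$, with parameters $Z_a$. Put
$$Q_v=Q(\cdot,v)\in V^*\otimes S_1,$$
where $S_d$ is the component of degree $d$. One more bracket $\{X_i,X_j\}'=\sum_vE^v_{ij}X^vX_iX_j$ is compatible with this family when $Q_v\wedge E^v=0$ for all $v$. We need to solve a slightly more general equation.

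{\bf Lemma 1.1.} {\bf 1.} If $\eta_a\in V^*$ and $\sum_a\omega^a\wedge\eta_a=0$, then all $\eta_a=0$.

{\bf 2.} Let $v\ne0$, $E\in\Lambda^2V^*\otimes S_d$ and $\eta_a\in V^*\otimes S_{d+1}$. If $Q_v\wedge E=\sum_a\omega^a\wedge\eta_a$, then
$$E=Q_v\wedge\theta+\sum_a\theta_a\omega^a$$
for some $\theta\in V^*\otimes S_{d-1}$ and $\theta_a\in S_d$. (Here $S_{-1}=0$.)

{\bf Proof.} Let $U\subset V^*$ be the annihilator of $V_v$. It is spanned by the forms $\omega^a(\cdot,v)$. Hence $Q_v=\sum_by_bu_b$, where $u_b$ is a basis of $U$ and the $y_b\in S_1$ are linearly independent. Choose a complement $T$ to $U$ in $V^*$, and denote by a bar the component of a $2$-form in $\Lambda^2T$.

Restricting the equation to $V_v$, we get $\eta_a\in U\otimes S$ by admissibility. The component of the equation in $U\otimes\Lambda^2T\otimes S$ is now
$$Q_v\otimes\bar E=\sum_a\eta_a\otimes\bar\omega^a.$$
The forms $\bar\omega^a$ are linearly independent and $S$ has no zero divisors. Therefore $\bar E=\sum_a\theta_a\bar\omega^a$ and $\eta_a=\theta_aQ_v$ for some $\theta_a\in S_d$. Taking $E=0$, we obtain the first statement.

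In general we get $Q_v\wedge(E-\sum_a\theta_a\omega^a)=0$. The complex $\Lambda V^*\otimes S$ with differential $Q_v\wedge$ is the tensor product of $\Lambda T$ and the Koszul complex of the regular sequence $(y_b)$. Its cohomology vanishes in exterior degrees less than $\dim U$. Since $\dim U\ge3$, the second statement follows. $\square$

The algebra $A$ also has a non-trivial deformation that is exactly linear in the parameter. Take $v\ne0$ and $u\in V_v$ not proportional to $v$. Let $c:V\times V\to\F_p$ be a bilinear form with $c(u,v)=1$ and $c(v,u)=0$. We regard $c$ as a function on $P\times P$ and put
$$g\circ g'=c(g,g')\,\Sigma,\qquad \Sigma=\sum_{f\in P}f.$$

{\bf Proposition 1.1.} The multiplication $a\bullet b=ab+\lambda\,a\circ b$ is associative for any $\lambda\in k$. For $\lambda\ne0$ the resulting algebra is not isomorphic to $A$. Hence $A$ is not geometrically rigid.

{\bf Proof.} Since $g\Sigma=\Sigma g=\Sigma$, the terms linear in $\lambda$ in the associativity identity give $c(g,g')+c(gg',g'')=c(g',g'')+c(g,g'g'')$, which holds by bilinearity. The quadratic terms vanish: $\Sigma\circ g=g\circ\Sigma=0$ because $p$ divides $|W|$.

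Preimages of $u$ and $v$ commute in $P$, so their commutator with respect to $\bullet$ equals $\lambda\Sigma$. For $\lambda\ne0$ the linear span of all $\bullet$-commutators is therefore $[A,A]+k\Sigma$. This space is larger than $[A,A]$, since the coefficient of the unity vanishes on $[A,A]$ but not on $\Sigma$. Thus a line through $A$ meets the orbit of $A$ in only one point. $\square$

\section{Arbitrary deformations}

Let $\cA$ be a deformation of $A$. It has a unity, and any lift of an invertible element of $A$ is invertible.

{\bf Definition.} A frame is a collection of lifts $x_1,\dots,x_n\in\cA$ of $g_1,\dots,g_n$.

Given a frame, put $q_{ij}=(x_i,x_j)$ for $i<j$, and $z_a=q_{i_aj_a}-1$. The {\it monomials}
$$x^vz^\beta=x_1^{v_1}\cdots x_n^{v_n}\,z_1^{\beta_1}\cdots z_m^{\beta_m},\qquad 0\le v_i,\beta_a<p,$$
form a basis of $\cA$ over $\cO$. We identify the exponent $v$ with an element of $V$. The {\it degree} of the monomial $b=x^vz^\beta$ is $|b|=\sum\beta_a$. Let $M_d$ be the span over $\cO$ of the monomials of degree at least $d$. Its image in $A$ is $J^d$.

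{\bf Theorem 2.1.} For any frame we have
\begin{equation}\label{filt}
M_dM_{d'}\subset M_{d+d'},\qquad [M_d,M_{d'}]\subset M_{d+d'+1}.
\end{equation}
Moreover, $M_d=\cJ^d$, where $\cJ$ is the ideal of $\cA$ generated by all commutators.

The last statement follows from (\ref{filt}). Indeed, (\ref{filt}) gives $\cJ^d\subset M_1^d\subset M_d$, and $M_d\subset\cJ^d$ because $z_a\in\cJ$. The proof of (\ref{filt}) takes Subsections 2.1--2.3.

\subsection{Construction of the limit bracket}

For monomials $b,b'$, expand $bb'$ and $[b,b']$ in monomials $b''$. Define the {\it defect} of a coefficient to be $|b|+|b'|-|b''|$ for the product and $|b|+|b'|+1-|b''|$ for the commutator. We must prove that all coefficients with positive defect vanish. They vanish modulo $t$.

Suppose that some of them are non-zero. Let $s>0$ be the minimum, over these coefficients, of the order in $t$ divided by the defect. Replacing $t$ by a root of $t$, we may assume that $s$ is an integer. For $a=\sum_ba_bb\in\cA\otimes K$ put
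$$\nu(a)=\min_b\,(\ord a_b+s|b|).$$
By the choice of $s$,
$$\nu(aa')\ge\nu(a)+\nu(a'),\qquad \nu([a,a'])\ge\nu(a)+\nu(a')+s.$$
Hence $\cB=\{a:\nu(a)\ge0\}$ is an $\cO$-algebra containing $\cA$. The algebra $C=\cB/t\cB$ is commutative, and $t^{-s}[\cdot,\cdot]$ induces a Poisson bracket on it.

We keep the notation $X_i$, $Z_a$ for the classes of $x_i$, $t^{-s}z_a$ in $C$. The monomials $X^vZ^\beta$ form a basis of $C$. In this basis the structure constants of the product and of the bracket are as follows. Those with negative defect are zero. Those with zero defect are the same as in $\cG$. At least one constant with positive defect is non-zero, by the choice of $s$. In particular, $C$ has an increasing filtration by degree in $Z$, its associated graded Poisson algebra is $\cG$, and $X_i^p=1$.

We shall prove that in $C$
\begin{equation}\label{goal}
\{Z_a,\cdot\}=0,\qquad \{X_i,X_j\}=Q(e_i,e_j)X_iX_j,\qquad Z_a^p=0.
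\end{equation}
These relations imply that all structure constants of $C$ are those of $\cG$, which is the required contradiction.

To calculate in $\cG$ rather than in $C$, we refine $\nu$. Let $\varepsilon$ be a positive infinitesimal, that is, order the group $\Z\oplus\Z\varepsilon$ lexicographically. Put $\sigma=s-\varepsilon$ and define the {\it height}
$$h(a)=\min_b\,(\ord a_b+\sigma|b|).$$
If $h(a)=\tau+d\sigma$, then the integers $\tau$ and $d$ are uniquely determined, and $\nu(a)=\tau+ds$. We have
\begin{equation}\label{h}
h(aa')\ge h(a)+h(a'),\qquad h([a,a'])\ge h(a)+h(a')+\sigma.
\end{equation}

If $h(a)\ge\tau+d\sigma$, then the coefficients of $t^\tau$ at the monomials of degree $d$ define an element of $\cG$ of degree $d$. We call it the {\it symbol} of $a$ in height $\tau+d\sigma$. In the products and commutators of monomials, all terms with non-zero defect have height strictly greater than the bounds (\ref{h}). Therefore the symbol of a product is the product of the symbols, and the symbol of a commutator is their bracket (\ref{G}). If $h(a)=\tau+d\sigma$, then the symbol of $a$ is the part of top degree of the class of $t^{-\nu(a)}a$ in $C$.

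\subsection{Minimal form of the commutators}

Write
$$q_{ij}=f_{ij}(z)+r_{ij},$$
where $f_{ij}(z)$ contains the monomials with $v=0$, and $r_{ij}$ contains the others. Comparing with $A$, we see that $r_{ij}\in t\cA$ and
\begin{equation}\label{f}
f_{ij}(z)=1+\gamma_{ij}+\sum_a\big(\omega^a_{ij}+O(t)\big)z_a+\hbox{terms of degree at least }2,
\end{equation}
where $\gamma_{ij}\in t\cO$. Also $f_{i_aj_a}=1+z_a$. Since $q_{ij}-1=[x_i,x_j]x_i^{-1}x_j^{-1}$, we have $h(q_{ij}-1)\ge\sigma$ and $\nu(q_{ij}-1)\ge s$. Put
$$\Delta_l(a)=x_lax_l^{-1}-a,\qquad w=\min h(r_{ij}),\qquad \rho=\min h(\Delta_lq_{ij}).$$
The minima are taken over all $i<j$ and all $l$, and may be infinite. Note that $h(\Delta_la)=h([x_l,a])$. The operator $\Delta_l$ raises height by at least $\sigma$, and on symbols it acts by
\begin{equation}\label{Delta}
X^v\phi(Z)\ \longmapsto\ Q_v(e_l)\,X^v\phi(Z).
\end{equation}

{\bf Lemma 2.1.} We have $\rho\ge w+\sigma$. Suppose in addition that $w=\tau+d\sigma$ with $d\le p-2$, and let $\sum_{v\ne0}X^vE^v_{ij}$ be the symbol of $r_{ij}$ in height $w$. Then the forms $E^v\in\Lambda^2V^*\otimes S_d$ can be written as
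\begin{equation}\label{E}
E^v=Q_v\wedge\theta^v+\sum_a\theta^v_a\omega^a,\qquad \theta^v\in V^*\otimes S_{d-1},\quad\theta_a^v\in S_d.
\end{equation}

{\bf Proof.} In this proof $\equiv$ means equality up to terms of height greater than $\rho$ (and exact equality if $\rho=\infty$).

Let $q$ be one of the $q_{ij}$. The derivation $\ad q$ takes each $x_l^{\pm1}$ to an element of height at least $\rho$. By the Jacobi identity it takes $[x_i,x_j]$ to an element of height at least $\rho+\sigma$. Since $q_{ij}-1=[x_i,x_j]x_i^{-1}x_j^{-1}$, it follows that $[q,q_{ij}]\equiv0$.

Let $i<j<l$. There are two ways to reverse the order of the factors in $x_ix_jx_l$. Associativity gives the following form of the Hall--Witt identity:
$$q_{ij}\,(q_{il}+\Delta_jq_{il})\,q_{jl}=(q_{jl}+\Delta_iq_{jl})\,q_{il}\,(q_{ij}+\Delta_lq_{ij}).$$
The elements $q_{ij}-1$ have positive height and their commutators are $\equiv0$. Hence
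\begin{equation}\label{cocycle}
\Delta_iq_{jl}-\Delta_jq_{il}+\Delta_lq_{ij}\equiv0.
\end{equation}
Furthermore, $h(\Delta_lz_a)\ge\rho$, and so $h(\Delta_lz^\beta)\ge\rho+(|\beta|-1)\sigma$. Formula (\ref{f}) now yields, for all $l$ and all $i<j$,
\begin{equation}\label{expand}
\Delta_lq_{ij}\equiv\sum_a\omega^a_{ij}\,\Delta_lz_a+\Delta_lr_{ij}.
\end{equation}

Assume that $\rho<w+\sigma$. Then $\Delta_lr_{ij}\equiv0$. Let $\eta_a(e_l)$ be the symbol of $\Delta_lz_a$ in height $\rho$, so that $\eta_a\in V^*\otimes\cG$. By (\ref{cocycle}) and (\ref{expand}) we have $\sum_a\omega^a\wedge\eta_a=0$. Lemma 1.1 gives $\eta_a=0$. Then (\ref{expand}) shows that all $\Delta_lq_{ij}\equiv0$, contrary to the definition of $\rho$.

Thus $\rho\ge w+\sigma$, and we may take symbols in height $w+\sigma$ in (\ref{cocycle}) and (\ref{expand}). Using (\ref{Delta}), we find that the coefficient of $X^v$ gives
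$$Q_v\wedge E^v+\sum_a\omega^a\wedge\eta^v_a=0$$
with some $\eta^v_a$. This equation has degree $d+1<p$ in $Z$, so it holds over $S$. It remains to apply Lemma 1.1. $\square$

{\bf Lemma 2.2.} One can change the frame, without changing $\nu$, $h$ and the elements $X_i,Z_a\in C$, in such a way that
\begin{equation}\label{normal}
\nu(r_{ij})>(p-1)s,\qquad \nu([x_l,z_a])>ps.
\end{equation}

{\bf Proof.} The second inequality follows from the first one, because $\rho\ge w+\sigma$. Suppose the first one fails. Then $w=\tau+d\sigma$ with $\tau+ds\le(p-1)s$. Since $r_{ij}\in t\cA$, we have $\tau\ge1$, and so $d\le p-2$. There are only finitely many such values of $w$. Hence it suffices to show that $w$ can be increased.

In this proof $\equiv$ means equality up to terms of height greater than $w$. Using (\ref{E}), define
$$\vartheta_i=t^\tau\sum_{v\ne0}x^v\,\theta^v(e_i)(z),\qquad \zeta_a=t^\tau\sum_{v\ne0}x^v\,\theta^v_a(z),$$
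where a polynomial in $Z$ is evaluated at $z$ by means of ordered monomials. Put $u_i=1-\vartheta_i$ and take the new frame $x_i'=u_ix_i$. If $d=0$, then $\vartheta_i=0$. Otherwise $h(\vartheta_i)\ge w-\sigma>0$. We have
$$q'_{ij}=u_i\,(u_j-\Delta_i\vartheta_j)\,q_{ij}\,(u_i-\Delta_j\vartheta_i)^{-1}\,u_j^{-1}.$$
By (\ref{h}), $[u_i,u_j]\equiv[u_l,q_{ij}]\equiv0$, and the elements $\Delta_i\vartheta_j$ have height at least $w$. Therefore
$$q'_{ij}\equiv q_{ij}-\Delta_i\vartheta_j+\Delta_j\vartheta_i\equiv f_{ij}(z)+\sum_a\omega^a_{ij}\zeta_a,$$
where the last step uses (\ref{Delta}) and (\ref{E}). For $(i,j)=(i_a,j_a)$ this reads $z_a'\equiv z_a+\zeta_a$. Since $h(\zeta_a)\ge w$, formula (\ref{f}) gives
\begin{equation}\label{better}
q'_{ij}\equiv f_{ij}(z').
\end{equation}

If $d=0$, the frame has not changed. If $d\ge1$, then
$$\nu(x_i'-x_i)\ge\tau+(d-1)s>0,\qquad \nu(z_a'-z_a)\ge\tau+ds>s.$$
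So each new monomial differs from the old one by an element with a greater value of $\nu$. It follows that $\nu$, $h$, $X_i$ and $Z_a$ are the same for the new frame. The element $f_{ij}(z')$ is a combination of new monomials with $v=0$. Hence (\ref{better}) implies $h(r'_{ij})>w$. $\square$

\subsection{The $p$-th powers}

Take a frame satisfying (\ref{normal}). Since $p\ge2$, we have $\{X_l,Z_a\}=0$ in $C$. By (\ref{f}) and (\ref{normal}),
\begin{equation}\label{pencil}
\{X_i,X_j\}=L_{ij}X_iX_j,\qquad L_{ij}=\bar\gamma_{ij}+\sum_aZ_a\omega^a_{ij},
\end{equation}
where $\bar\gamma_{ij}\in k$ is the value of $t^{-s}\gamma_{ij}$ at $t=0$. We extend $L_{ij}$ to all $i,j$ as an alternating matrix. Note that $L_{i_aj_a}=Z_a$. Thus $Z_a$ is expressed through the $X_i$ and their brackets, and the Jacobi identity gives $\{Z_b,Z_a\}=0$. So the $Z_a$ are Casimir elements, and (\ref{pencil}) is a family of compatible brackets depending linearly on them. We now find the equations satisfied by the parameters of this family.

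{\bf Lemma 2.3.} $L_{ij}^p=0$ for all $i,j$.

{\bf Proof.} Fix $i$. The derivation $t^{-s}\ad x_i$ preserves $\cB$ and induces $\{X_i,\cdot\}$ on $C$. The $p$-th power of the latter takes $X_j$ to $L_{ij}^pX_i^pX_j=L_{ij}^pX_j$. In characteristic $p$,
\begin{equation}\label{jac}
(t^{-s}\ad x_i)^p=t^{-ps}\ad(x_i^p).
\end{equation}
Write $x_i^p=\phi(z)+y$, where $\phi(z)$ contains the monomials with $v=0$ and $y$ contains the others. Since $g_i^p\in W$, we have $y\in t\cA$. By (\ref{normal}), $\nu([\phi(z),x_j])>ps$. Hence $\nu([y,x_j])\ge ps$ for all $j$, and
\begin{equation}\label{Lp}
L_{ij}^p\ \hbox{ is the class of }\ t^{-ps}\,[y,x_j]\,x_j^{-1}\ \hbox{ in }C.
\end{equation}
It is therefore enough to prove that $\nu(y)>(p-1)s$.

Suppose not. Then $h(y)=\tau+d\sigma$ with $\tau\ge1$ and $\tau+ds\le(p-1)s$, so $d\le p-2$. Let $\sum_{v\ne0}X^vY_v$ be the symbol of $y$. The symbol of $[y,x_j]x_j^{-1}$ in height $\tau+(d+1)\sigma$ is
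$$H=\sum_{v\ne0}X^vH_v,\qquad H_v=Q(v,e_j)\,Y_v.$$
Since $d+1<p$ and $Q_v\ne0$ for $v\ne0$, we can choose $j$ with $H\ne0$. Then $\nu([y,x_j])=\tau+(d+1)s$. This number is at most $ps$, so it equals $ps$.

By (\ref{Lp}), $H$ is the part of top degree of the Casimir element $L_{ij}^p$ of $C$. Hence $H$ is a Casimir element of $\cG$, and $Q_v(e_l)H_v=0$ in $S/(Z_1^p,\dots,Z_m^p)$ for all $l$ and $v$. For $v\ne0$ the linear forms $Q_v(e_l)$ span a space of dimension at least $3$. The ideal $(Z_1^p,\dots,Z_m^p)$ is invariant under linear changes of variables, so we may assume that this space contains $Z_1$ and $Z_2$. Then $H_v$ is divisible by $Z_1^{p-1}Z_2^{p-1}$. But its degree is $d+1\le p-1$, so $H_v=0$. This contradicts $H\ne0$. $\square$

{\bf End of the proof of Theorem 2.1.} For $(i,j)=(i_a,j_a)$, Lemma 2.3 gives $Z_a^p=0$. For arbitrary $i,j$ it then gives $\bar\gamma_{ij}^p=0$, that is, $\bar\gamma_{ij}=0$. This proves (\ref{goal}) and the theorem. $\square$

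{\bf Remark.} Identity (\ref{jac}) is the reason why the argument does not apply to the lift $\Z_pP$ of $\F_pP$, whose generic fibre is semi-simple. There the parameters of the family satisfy an equation with distinct roots.

{\bf Corollary 2.1.} The algebra $\cA\otimes\bar K$ is local.

{\bf Proof.} By Theorem 2.1 the ideal $\cJ$ is nilpotent, and $R=\cA/\cJ$ is a commutative local $\cO$-algebra, free of rank $p^n$ and generated by the $x_i$. The $R$-module $M_1/M_2$ is free with basis $z_1,\dots,z_m$. Write $[f,f']=\sum_a\pi^a(f,f')z_a$ modulo $M_2$. By (\ref{filt}), each $\pi^a(x_i,\cdot)$ is a derivation of $R$. Its value on $x_j$ equals $\omega^a_{ij}$ modulo the maximal ideal.

The $mn\times n$ matrix $(\omega^a_{ij})$ has rank $n$, since $V_v\ne V$ for $v\ne0$. Taking $R$-linear combinations, we obtain derivations $\partial_j$ of $R$ with $\partial_jx_l=\delta_{jl}$. Therefore $R\otimes\bar K=\bar K[x_1,\dots,x_n]/I$, where the ideal $I$ is stable under partial derivatives. Let $(a_1,\dots,a_n)$ be a zero of $I$. Taylor's formula shows that $I$ is contained in the ideal generated by all $(x_j-a_j)^p$. Both ideals have codimension $p^n$, so they coincide. Thus $R\otimes\bar K$ is local, and so is $\cA\otimes\bar K$. $\square$

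\section{Degenerations and rigidity}

A degeneration can be non-trivial even when it preserves a filtration. To exclude this, we use the fact that the family of brackets (\ref{G}) has almost no symmetries.

{\bf Lemma 3.1.} The group of automorphisms of the graded Poisson algebra $\cG$ is finite.

{\bf Proof.} Regard this group as a reduced algebraic group. An element $\partial$ of its Lie algebra is a derivation of degree $0$ of both the product and the bracket. It preserves the radical of $k[V]$, since all automorphisms do. We show that $\partial=0$.

The Poisson algebra $\cG$ is graded by $V$. So $\partial=\sum_v\partial_v$, where each $\partial_v$ is a derivation of both operations, and
$$\partial_vX^u=\lambda_v(u)X^{u+v},\qquad \partial_vZ_a=y_{v,a}X^v,\qquad \lambda_v\in V^*,\quad y_{v,a}\in S_1.$$
Applying $\partial_v$ to the bracket (\ref{G}), we get
$$\sum_ay_{v,a}\,\omega^a=Q_v\wedge\lambda_v.$$
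The right hand side vanishes on $V_v$, and the $\omega^a$ are linearly independent there. Hence $y_{v,a}=0$ for all $v$, and $\omega^a(\cdot,v)\wedge\lambda_v=0$ for all $a$. If $v\ne0$, then the forms $\omega^a(\cdot,v)$ span a space of dimension at least $3$, so $\lambda_v=0$. Finally, $\partial(X^u-1)=\lambda_0(u)X^u$ must lie in the radical, so $\lambda_0=0$. $\square$

We use two standard facts about orbits (\cite{Bo}, 1.8 and 4.10). An orbit is locally closed, and its boundary consists of orbits of smaller dimension. The orbits of a unipotent group on an affine variety are closed (the Kostant--Rosenlicht theorem).

{\bf Theorem 3.1.} If $A$ is a degeneration of a $k$-algebra $B$, then $B\cong A$.

{\bf Proof.} Choose a curve in $GL_{|P|}$ whose image in the orbit of $B$ has $A$ in its closure. Completing the normalized curve at the corresponding point, we obtain a deformation $\cA$ of $A$ and an isomorphism $\cA\otimes K\cong B\otimes K$. This isomorphism respects the powers of the commutator ideals. By Theorem 2.1, the powers of the commutator ideal of $B$ have the same dimensions as the $J^d$ and satisfy (\ref{filt}).

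Let $N=\oplus_dN_d$ be the graded vector space underlying $\cG$, filtered by the subspaces $N_{\ge d}$. Identify $\cA$ with $N\otimes\cO$ by means of the monomials. Identify $B$ with $N$ so that the powers of its commutator ideal become $N_{\ge d}$. The group preserving the filtration is $\Gamma\ltimes\Upsilon$, where $\Gamma=\prod_dGL(N_d)$ and $\Upsilon$ is unipotent. The multiplications $\mu_t$ of $\cA$ and $\mu_B$ of $B$ are related by
$$\mu_t=\gamma\,\upsilon\,\mu_B,\qquad \gamma\in\Gamma(K),\quad\upsilon\in\Upsilon(K).$$

For a multiplication $\mu$ satisfying (\ref{filt}), let $\gr\mu$ be the pair formed by the associated graded product and the bracket of degree $1$. The map $\gr$ is linear, $\Gamma$-equivariant and $\Upsilon$-invariant. Hence $\gr\mu_t=\gamma\cdot\gr\mu_B$. So the point $\gr\mu_0$, which is the Poisson algebra $\cG$, lies in the closure of the orbit $Y=\Gamma\cdot\gr\mu_B$.

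By Lemma 3.1 the orbit of $\gr\mu_0$ has dimension $\dim\Gamma$. It cannot lie in the boundary of $Y$, so it coincides with $Y$. Thus $\gr\mu_t$ is an $\cO$-point of $Y$. The orbit map $\Gamma\to Y$ has finite fibres, so it is finite over a dense open set, and hence everywhere by homogeneity. By the valuative criterion of properness, $\gamma\in\Gamma(\cO)$.

Now $\gamma^{-1}\mu_t=\upsilon\,\mu_B$ is defined over $\cO$, and its generic point lies in the closed set $\Upsilon\cdot\mu_B$. So its value $\gamma(0)^{-1}\mu_0$ at $t=0$ lies in this set too. Therefore $A\cong B$. $\square$

{\bf Theorem 3.2.} No irreducible component of $\Alg_{|P|}$ passing through $A$ contains a dense orbit. No deformation of $A$ is geometrically rigid.

{\bf Proof.} Suppose that the orbit of $B$ is dense in a component containing $A$. This orbit contains a point lying on no other component. Since $GL_{|P|}$ is connected, it preserves each component, and so the orbit is open in $\Alg_{|P|}$. By Theorem 3.1 it is the orbit of $A$. This contradicts Proposition 1.1.

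Suppose now that $\cA\otimes\bar K$ has an open orbit. The closure of this orbit is an irreducible component over $\bar K$. As $k$ is algebraically closed, this component is defined over $k$ and its $k$-points are dense. Hence the orbit contains an algebra $B$ defined over $k$, and the orbit of $B$ is dense in the component over $k$. The component contains the generic point of the deformation, and therefore contains $A$. This was excluded above. $\square$

Corollary 2.1 and Theorems 3.1 and 3.2 together give the Main Theorem.

{\bf Remark.} A deformation over any field extends to its algebraic closure. So the conjecture fails for $P$ over every field of characteristic $p$, in particular over $\F_p$.

\section{Case of a generic commutator map}

Let $V=\F_p^n$ and $W=\F_p^m$. Every admissible alternating map $\omega:V\times V\to W$ comes from an admissible group. Indeed, choose a bilinear map $b$ with $b(v,v')-b(v',v)=\omega(v,v')$, and define a product on $V\times W$ by
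$$(v,w)(v',w')=(v+v',\,w+w'+b(v,v')).$$
The commutator subgroup is $W$, because the $\omega^a$ are linearly independent. The isomorphism class of the group determines $\omega$ up to $GL(V)\times GL(W)$.

{\bf Theorem 4.1.} Let $4\le m\le n-5\sqrt n-3$. The proportion of alternating maps $V\times V\to W$ that are not admissible is at most
$$p^{\,7-(m-3)(n-3)}+2p^{-n}.$$

{\bf Proof.} Choose $\omega$ uniformly at random. Fix $v\ne0$ and a complement $V'$ to the line spanned by $v$. The restrictions of $\omega(\cdot,v)$ and of $\omega$ to $V'$ are independent and uniformly distributed.

At most $p^{2(n-1+m)}$ linear maps $V'\to W$ have rank at most $2$. So the first condition of admissibility fails at $v$ with probability at most $p^{2(n-1+m)-m(n-1)}$. Multiplying by $p^n$, we obtain the first term of the bound.

Now fix $\omega(\cdot,v)$. Put $T=V_v\cap V'$ and $\kappa=\dim T$. Then $\kappa\ge n-1-m\ge5\sqrt n+2$, and $\omega|_T$ is uniformly distributed. The forms $\omega^a$ on $V_v$ are pulled back from $T$. If the second condition of admissibility holds with $T$ in place of $V_v$, then the $\omega^a|_T$ are linearly independent, and the condition holds for $V_v$ as well.

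Let $\eta_1,\dots,\eta_m$ be linear forms on $T$ spanning a space of dimension $r\ge1$. The linear map $\omega\mapsto\sum_a\omega^a\wedge\eta_a$ to the $3$-forms on $T$ has rank
$$\binom{\kappa}{3}-\binom{\kappa-r}{3}\ \ge\ \frac{r}{\kappa}\binom{\kappa}{3}\ =\ \frac{r(\kappa-1)(\kappa-2)}{6}\ \ge\ 4rn.$$
There are at most $p^{r(m+\kappa)}\le p^{2rn}$ such collections $(\eta_a)$. Hence the second condition fails at $v$ with probability at most $\sum_{r\ge1}p^{-2rn}\le2p^{-2n}$. Multiplying by $p^n$, we obtain the second term. $\square$

{\bf Corollary 4.1.} For fixed $p$ and $N\to\infty$, there are at least $p^{2N^3/27-O(N^2)}$ pairwise non-isomorphic groups of order $p^N$ whose group algebras in characteristic $p$ have no geometrically rigid deformation.

{\bf Proof.} We follow Higman's count \cite{Hi}. Take $m=\lfloor N/3\rfloor$ and $n=N-m$. For large $N$, at least half of the $p^{mn(n-1)/2}$ alternating maps are admissible by Theorem 4.1. An orbit of $GL(V)\times GL(W)$ contains at most $p^{n^2+m^2}$ of them. It remains to apply Theorem 3.2. $\square$

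By \cite{Hi,Si}, the number of all groups of order $p^N$ is $p^{2N^3/27+O(N^{8/3})}$. Thus the leading term of the exponent is the same for the counterexamples as for all $p$-groups.

\vspace{8mm} \centerline{\Large\bf Conclusion}
\medskip

We have shown that the group algebra of an admissible $p$-group is not a degeneration of any other algebra, and that every component of the variety of algebras through it carries moduli. Yet it is the reduction modulo $p$ of the ring $\Z P$, whose generic fibre is separable. The obstruction lies in a linear family of compatible brackets on $k[P/[P,P]]$. The family is determined by the group up to constant terms, and in characteristic $p$ its parameters are forced to be nilpotent.

Admissibility is a sufficient condition, and we have not tried to make the examples as small as possible. Our argument says nothing about extraspecial groups, where the family has one member, or about the unitriangular $3\times3$ groups over $\F_q$, where the forms $\omega^a$ have linear syzygies. It would be useful to find the brackets compatible with (\ref{G}) in these cases and to decide which of them come from deformations. Another natural problem is to describe all components of $\Alg_{|P|}$ through $kP$ for an admissible group $P$.

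\end{document}
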